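\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\LP}{\mathcal{LP}}
\DeclareMathOperator{\per}{per}


\begin{document}
\title[Local limit theorems for finite free convolutions]{Local limit theorems for finite free convolutions and repeated differentiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper determines the microscopic arrangement of the roots of a finite free convolution. We prove that weak convergence of the root distributions of the two factors already forces the roots of the convolution to become equally spaced in the bulk, provided that the limit laws are non-degenerate and are not both supported on two points. The result holds for additive convolution and for multiplicative convolution on the half-line and on the circle, and it comes with a Plancherel--Rotach formula. For repeated differentiation we obtain such a formula with an error bound that is uniform over the whole Laguerre--P\'olya class. This proves the cosine universality conjecture for real-rooted entire functions with regularly distributed zeros, without any symmetry assumption.
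\end{abstract}

\maketitle

\section{introduction}
Let $p$ and $q$ be monic polynomials with roots $a_1,\dots,a_N$ and $b_1,\dots,b_N$. Their finite free additive and multiplicative convolutions are the normalized permanents
\[
p\boxplus_N q\,(x)=\frac{1}{N!}\per\,[x-a_i-b_j],\qquad p\boxtimes_N q\,(x)=\frac{1}{N!}\per\,[x-a_ib_j].
\]
These operations go back to Walsh and Szeg\H{o}. Marcus, Spielman and Srivastava \cite{MSS} recognized them as expected characteristic polynomials of sums and products of randomly rotated matrices. As $N\to\infty$, their root distributions converge weakly to the free convolutions $\boxplus$ and $\boxtimes$; see \cite{AP,AGP,Fujie}. Weak convergence, however, does not see the gaps between neighboring roots, and it is these gaps that we study here.

Gorin and Marcus \cite{GM} identified finite free convolution as the case $\beta=\infty$ of the addition and multiplication of $\beta$-ensembles. For sums of unitarily invariant matrices, the local statistics in the bulk are universal \cite{CL}. The corresponding problem at $\beta=\infty$ is whether the roots of $p\boxplus_Nq$ always form an approximate arithmetic progression locally, however irregular the roots of $p$ and $q$ may be. Our first result (Theorem \ref{thm:local}) answers this affirmatively, on $\R$, on the half-line $\R_+$ and on the unit circle $\T$. Suppose that the root distributions of the factors converge weakly to non-degenerate laws, not both supported on two points, and let $\rho$ be the density of their free convolution. Then the gap at a bulk point $x$ is asymptotic to $1/(N\rho(x))$, and the ratio of two adjacent gaps is $1+O(1/N)$. No moment condition, rate of convergence or separation of roots is assumed.

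Results on this scale are known when one factor has a special form. Gorin and Kleptsyn \cite{GK} obtained the lattice limit by steepest descent for derivatives whose order is proportional to the degree. Campbell and Jalowy \cite{CJ} study the asymptotics of the polynomials produced by Laguerre--P\'olya differential operators, which correspond to freely infinitely divisible laws. We know of no earlier local limit theorem for two general factors.

Next, we turn to repeated differentiation of entire functions. The \emph{cosine universality} conjecture of Berry \cite{Berry}, Farmer and Rhoades \cite{FR}, and Farmer \cite{Farmer} predicts that if $f$ is a real entire function whose zeros are real and reasonably distributed, then
\begin{equation}\label{eq:CU}
A_ne^{B_nz}f^{(n)}(C_nz+D_n)\to\cos\pi z\qquad(n\to\infty)
\end{equation}
for suitable real constants. Zeros of constant density are treated in \cite{FR}, the Riemann $\Xi$-function in \cite{Ki}, and Poisson distributed zeros in \cite{PS}. Campbell, O'Rourke and Renfrew \cite{COR} proved \eqref{eq:CU} for a class of even functions whose zeros have a regularly varying counting function. We attach an explicit number $M$ to a Laguerre--P\'olya function $f$, an order $n$ and a point $x$. Theorems \ref{thm:PR} and \ref{thm:cos} show that, near $x$, the normalized derivative $f^{(n)}$ is a cosine up to an error $O(1/M)$, with constants independent of $f$, $n$ and $x$. We deduce \eqref{eq:CU} under a lower bound on the density of zeros which requires neither symmetry nor regular variation (Theorem \ref{thm:CU}). For even functions, the condition $M\to\infty$ is also necessary (Proposition \ref{prop:even}).

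The method comes from the work of Anshelevich, Wang and Zhong \cite{AWZ} on densities of free convolution powers. They convert weak convergence into locally uniform convergence of an explicit inverse of the subordination function, built from Boolean transforms. They then use the argument principle to carry the subordination function across the support. They also exploit the fact that this function is the transform of a freely infinitely divisible law. We use the first idea in Lemma \ref{lem:cont} and Theorem \ref{thm:CU}, and the second in Section 5.1. (For two additive factors, the stability of subordination functions is also known from \cite{Kargin,BES}.) In our setting the continued subordination functions are saddle points, and the main task is to find contours through them that work for arbitrary roots.

Several other ingredients have precedents. Permanents of rank two are related to finite free convolutions in \cite{KSY}, and matrix scaling is related to free convolution outside the support in \cite{AJ}. Theorem \ref{thm:per} is an oscillatory counterpart of McCullagh's approximation \cite{McC} for positive doubly stochastic matrices. The estimate in Lemma \ref{lem:decay} refines a use of the arithmetic-geometric mean inequality found in \cite{HN}. For even functions at the origin, Theorem \ref{thm:PR} reduces to a coefficient estimate of Hayman's type \cite{Hayman}.

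Four sections follow. Section 2 contains background material, and Section 3 proves an asymptotic formula for real permanents of rank two. The local limit theorems for finite free convolutions are in Section 4, and repeated differentiation is the subject of Section 5.

\section{preliminaries}

\subsection{Finite free convolutions}
Three settings will be treated together.
\begin{enumerate}[(A)]
\item The roots lie in $\R$, and the operation is additive. Put $\U=\C^+$, $y=1$ and $L_x(a,b)=x-a-b$.
\item The roots lie in $\R_+$, and the operation is multiplicative. Put $\U=\C^+$, $y=1/x$ and $L_x(a,b)=x-ab$.
\item The roots lie in $\T$, and the operation is multiplicative. Let $\U$ be the unit disc $\D$, and put $y=e^{-ix}$ and $L_x(a,b)=2\sin\frac12(x-\arg a-\arg b)$.
\end{enumerate}
Here $\C^{\pm}$ are the open upper and lower half-planes. In each setting we write
\begin{equation}\label{eq:r}
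r(x)=\frac{1}{N!}\per\,[L_x(a_i,b_j)].
\end{equation}
Thus $r=p\boxplus_Nq$ in (A) and $r=p\boxtimes_Nq$ in (B), while in (C) the function $r(x)$ is a constant multiple of $e^{-iNx/2}\,p\boxtimes_Nq\,(e^{ix})$. By the theorems of Walsh and Szeg\H{o} (see \cite{Szego,MSS}), all zeros of $r$ are real. The \emph{root distribution} of $p$ is $N^{-1}\sum_i\delta_{a_i}$, and $\Rightarrow$ denotes weak convergence. A law is \emph{non-degenerate} if it is not a point mass.

\subsection{Subordination in the bulk}
Let $\mu$ be a non-degenerate law on the relevant set, and let $w\in\U$. In (A) we define
\[
\frac1{F_\mu(w)}=\int\frac{d\mu(a)}{w-a},\qquad h_\mu(w)=F_\mu(w)-w,\qquad u_\mu(w,a)=1-\frac{F_\mu(w)}{w-a},
\]
and $\Phi_\mu(x,w)=x+h_\mu(w)$. In (B) and (C) we define
\[
\frac1{1-\eta_\mu(w)}=\int\frac{d\mu(a)}{1-aw},\qquad h_\mu(w)=\frac{\eta_\mu(w)}{w},\qquad u_\mu(w,a)=\frac{h_\mu(w)-a}{1-aw},
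\]
and $\Phi_\mu(x,w)=y\,h_\mu(w)$. In each case $h_\mu$ is an analytic self-map of $\U$. If it is a M\"obius map, then $\mu$ is supported on two points. The convergence $\mu_N\Rightarrow\mu$ implies $h_{\mu_N}\to h_\mu$ locally uniformly. The definitions and their derivatives give
\begin{equation}\label{eq:u}
\int u_\mu(w,a)\,d\mu(a)=0,\qquad\int u_\mu(w,a)^2\,d\mu(a)=h_\mu'(w).
\end{equation}
(In (B) and (C), use $wu_\mu(w,a)=1-(1-\eta_\mu(w))/(1-aw)$.)

We need analytic subordination in the following form \cite{BB}. Given non-degenerate laws $\mu$ and $\nu$, there are analytic self-maps $\omega_1,\omega_2$ of $\U$ such that, in (A),
\[
\omega_2(z)=z+h_\mu(\omega_1(z)),\quad\omega_1(z)=z+h_\nu(\omega_2(z)),\quad F_{\mu\boxplus\nu}=F_\mu\circ\omega_1=F_\nu\circ\omega_2,
\]
and, in (B) and (C),
\[
\omega_2(z)=zh_\mu(\omega_1(z)),\quad\omega_1(z)=zh_\nu(\omega_2(z)),\quad\eta_{\mu\boxtimes\nu}=\eta_\mu\circ\omega_1=\eta_\nu\circ\omega_2.
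\]
(Laws of mean zero on $\T$ are included by approximation and Montel's theorem.) The boundary form of these equations is the system
\begin{equation}\label{eq:sys}
\omega_2=\Phi_\mu(x,\omega_1),\qquad\omega_1=\Phi_\nu(x,\omega_2),\qquad\omega_1,\omega_2\in\U.
\end{equation}
Given a solution of \eqref{eq:sys}, we write
\begin{align*}
F&=\omega_1+\omega_2-x=F_\mu(\omega_1)=F_\nu(\omega_2)&&\text{in (A)},\\
\eta&=\omega_1\omega_2/y=\eta_\mu(\omega_1)=\eta_\nu(\omega_2)&&\text{in (B) and (C)}.
\end{align*}
We also set $\lambda=y^2h_\mu'(\omega_1)h_\nu'(\omega_2)$ and, in the three settings respectively,
\begin{equation}\label{eq:Lambda}
\Lambda=\frac1F,\qquad\Lambda=\frac1{x(1-\eta)},\qquad\Lambda=\frac i2\,\frac{1+\eta}{1-\eta}.
\end{equation}

The \emph{bulk} of the free convolution of $\mu$ and $\nu$ is the open set of real $x$ near which this law is absolutely continuous with a positive real-analytic density $\rho$. In (C), $\rho(x)$ means the density at $e^{ix}$ relative to arc length.

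\begin{prop}\label{prop:bulk}
Let $\mu,\nu$ be non-degenerate and not both supported on two points, and let $x$ be in the bulk. Then \eqref{eq:sys} has exactly one solution. It satisfies $|\lambda|<1$ and $|\Im\Lambda|=\pi\rho(x)$.
\end{prop}
\begin{proof}
Let $z\in\U$ tend to $x$ in (A), and to $y$ in (B) and (C). Since $\rho$ is analytic and positive at $x$, the function $F_{\mu\boxplus\nu}(z)$, respectively $\eta_{\mu\boxtimes\nu}(z)$, has a limit $F$, respectively $\eta$, in $\U$. By Stieltjes or Poisson inversion, the number \eqref{eq:Lambda} formed with this limit satisfies $|\Im\Lambda|=\pi\rho(x)$.

We claim that one of $\omega_1(z),\omega_2(z)$ has a cluster point in $\U$. In (A), the sum of their imaginary parts tends to $\Im F>0$. So, along a sequence and after relabeling, $\Im\omega_1(z)$ is bounded away from zero. Then $\omega_1(z)$ is bounded, because $1/F_\mu(\omega_1(z))\to1/F\ne0$. In (B), the sum of the arguments tends to $\arg\eta\in(0,\pi)$, so we may assume that $\arg\omega_1(z)$ stays in a compact subset of $(0,\pi)$. As $w$ tends to $0$ or $\infty$ in such a sector, $\int(1-aw)^{-1}d\mu(a)$ has a real limit. Since $1/(1-\eta)$ is not real, the claim follows. In (C), it suffices to note that $|\omega_1(z)\omega_2(z)|\to|\eta|<1$.

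Since $h_\mu$ and $h_\nu$ map $\U$ into itself, the other subordination function converges in $\U$ along the same sequence. This gives a solution of \eqref{eq:sys} with the above value of $F$ or $\eta$. Finally, $\omega_1$ is a fixed point of the self-map $w\mapsto\Phi_\nu(x,\Phi_\mu(x,w))$ of $\U$, and $\lambda$ is the derivative there. One of $h_\mu,h_\nu$ is not an automorphism, so the Schwarz--Pick lemma gives $|\lambda|<1$ and uniqueness.
\end{proof}

\subsection{The Laguerre--P\'olya class}
The class $\LP$ consists of the functions
\begin{equation}\label{eq:LP}
f(z)=Cz^me^{bz-\gamma z^2/2}\prod_j(1-z/a_j)e^{z/a_j},
\end{equation}
where $C\neq0$, $b$ and $a_j\ne0$ are real, $m\geq0$ is an integer, $\gamma\ge0$ and $\sum a_j^{-2}<\infty$. These are exactly the non-zero locally uniform limits of real polynomials with only real roots \cite[Chapter VIII]{Levin}. The class contains the functions \eqref{eq:r}. It is preserved by differentiation (unless the result is zero), by real affine changes of variable, and by multiplication with real exponentials.

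\begin{defn}
A sequence $R_k\in\LP$ has a \emph{cosine limit} at the points $x_k\in\R$ with densities $d_k>0$ if there are real numbers $A_k,B_k,\vartheta_k$ such that
\begin{equation}\label{eq:coslim}
A_ke^{B_kt}R_k(x_k+t/d_k)-\cos(\pi t+\vartheta_k)\to0
\end{equation}
locally uniformly for $t\in\C$.
\end{defn}

In this case Hurwitz's theorem shows that the zeros within $O(1/d_k)$ of $x_k$ are eventually simple, with gaps asymptotic to $1/d_k$. The next fact is classical, and we include its short proof.

\begin{lemma}\label{lem:real}
If \eqref{eq:coslim} holds uniformly on bounded real intervals, then it holds locally uniformly in $\C$.
\end{lemma}
\begin{proof}
After passing to a subsequence and translating, we have functions $f_k\in\LP$ converging to $\cos\pi t$ uniformly on $[-\varepsilon,\varepsilon]$, where $\varepsilon=1/4$. For large $k$, $f_k$ has no zero in this interval. Write it in the form \eqref{eq:LP}, and put $\sigma_k=\gamma+\sum a_j^{-2}$. Then
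\[
f_k(\varepsilon)f_k(-\varepsilon)\le f_k(0)^2e^{-\sigma_k\varepsilon^2},
\]
so $\sigma_k$ is bounded. The inequality $|(1-w)e^w|\le e^{|w|^2/2}$ gives
\[
|f_k(t)|\le|f_k(0)|\exp\left(b_k\Re t+\sigma_k|t|^2/2\right),\qquad t\in\C.
\]
Taking $t=\pm\varepsilon$ shows that $b_k$ is bounded. Hence $\{f_k\}$ is locally bounded, and Vitali's theorem applies.
\end{proof}

\section{real permanents of rank two}
Let $L:\C\times\C\to\R$ be bilinear over $\R$. Let $\phi_i,\psi_i$, $1\le i\le N$, be non-zero complex numbers, and put $\zeta_i=\overline{\phi_i}/\phi_i$ and $\xi_j=\overline{\psi_j}/\psi_j$. Throughout this section we assume that the $\zeta_i$ are not all equal, that the $\xi_j$ are not all equal, and that every row and every column of the matrix
\[
k_{ij}=\frac{L(\phi_i,\psi_j)}{\phi_i\psi_j}
\]
has average $1$. We introduce the quantities
\[
T=\prod_i\phi_i\psi_i,\quad c=\frac1N\sum_i\zeta_i,\quad K=N(1-|c|^2),\quad\lambda=\frac1{N^2}\sum_{i,j}(k_{ij}-1)^2 .
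\]
Our aim is to evaluate $\per\,[L(\phi_i,\psi_j)]$ when $K$ is large.

We may multiply all $\phi_i$ by a unimodular constant, divide all $\psi_j$ by it, and adjust $L$ accordingly. This does not change the permanent, $T$, $K$ or $\lambda$, so we assume that $0\le c<1$. Set
\[
D(s)=1-2c\,\Re s+|s|^2,\qquad W(s)=\frac{\prod_i(1-\zeta_is)(1-\xi_i\bar s)}{D(s)^N}.
\]

\begin{lemma}\label{lem:int}
The $\xi_j$ have average $c$, and $\lambda=\alpha\beta$, where
\[
\alpha=\frac1K\sum_i(\zeta_i-c)^2,\qquad\beta=\frac1K\sum_j(\xi_j-c)^2,\qquad|\alpha|,|\beta|\le1.
\]
Moreover, with $dA$ denoting area measure,
\[
\frac1{N!}\per\,[L(\phi_i,\psi_j)]=2\Re(TJ),\qquad J=\frac{(N+1)(1-c^2)}{\pi}\int_\D\frac{W(s)}{D(s)^2}\,dA(s).
\]
\end{lemma}
\begin{proof}
There are $\kappa,\kappa'\in\C$ such that $L(\phi,\psi)=2\Re(\kappa\phi\psi-\kappa'\phi\bar\psi)$. Hence
\[
k_{ij}=\kappa+\bar\kappa\zeta_i\xi_j-\kappa'\xi_j-\overline{\kappa'}\zeta_i.
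\]
Average over $i$. Since the $\xi_j$ are not all equal, we obtain $\kappa'=\bar\kappa c$ and $\kappa(1-c^2)=1$. Averaging over $j$ now shows that the $\xi_j$ have average $c$. Therefore
\[
k_{ij}=1+u_iv_j,\qquad u_i=\frac{\zeta_i-c}{\sqrt{1-c^2}},\quad v_j=\frac{\xi_j-c}{\sqrt{1-c^2}}.
\]
This gives $\lambda=\alpha\beta$. The bounds on $\alpha$ and $\beta$ follow from the identity $\sum|\zeta_i-c|^2=\sum|\xi_j-c|^2=K$.

Let $e_m$ denote the elementary symmetric polynomials. Expansion of the permanent, followed by the beta integral in polar coordinates, yields
\[
\frac{\per\,[k_{ij}]}{N!}=\sum_{m=0}^N\frac{e_m(u)e_m(v)}{\binom Nm}=\frac{N+1}\pi\int_\C\frac{\prod_i(1-u_iz)(1-v_i\bar z)}{(1+|z|^2)^{N+2}}\,dA(z).
\]
Substitute $z=\sqrt{1-c^2}\,s/(1-cs)$. Then
\begin{equation}\label{eq:subst}
1-u_iz=\frac{1-\zeta_is}{1-cs},\qquad1+|z|^2=\frac{D(s)}{|1-cs|^2},\qquad dA(z)=\frac{(1-c^2)\,dA(s)}{|1-cs|^4},
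\end{equation}
and we obtain the integral defining $J$, extended over all of $\C$. The inversion $s\mapsto1/\bar s$ preserves the measure $D^{-2}dA$, and $W(1/\bar s)=\overline{W(s)}\prod_i\zeta_i\xi_i$. Thus the exterior of $\D$ contributes $\overline J\,\overline T/T$. Multiplication by $T$ completes the proof.
\end{proof}

The next estimate shows that the origin dominates this integral, wherever the points $\zeta_i$ and $\xi_j$ may lie.

\begin{lemma}\label{lem:decay}
For $s\in\D$, we have
\[
|W(s)|\le\exp\left(-\frac{K(1-|\lambda|)|s|^2}{8D(s)}\right).
\]
\end{lemma}
\begin{proof}
The positive numbers $t_i=|1-\zeta_is|^2/D$ satisfy $t_i-1=-2\Re((\zeta_i-c)s)/D$, so their average is $1$. Also, $\max(1,t_i)\le4/D$. Since
\[
t-1-\log t=\int_1^t\frac{v-1}v\,dv\ge\frac{(t-1)^2}{2\max(1,t)},\qquad t>0,
\]
we get
\[
\sum_i\log t_i\le-\frac1{2D}\sum_i\bigl[\Re((\zeta_i-c)s)\bigr]^2=-\frac K{4D}\left(|s|^2+\Re(\alpha s^2)\right)\le-\frac{K(1-|\alpha|)|s|^2}{4D}.
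\]
The same bound, with $\beta$ in place of $\alpha$, holds for $t_j'=|1-\xi_j\bar s|^2/D$. It remains to note that $|W|^2=\prod_it_it_i'$ and $2-|\alpha|-|\beta|\ge1-|\alpha\beta|$.
\end{proof}

All square roots below are principal.

\begin{thm}\label{thm:per}
For every $\delta>0$ there is a constant $C_\delta$, depending only on $\delta$, such that $|\lambda|\le1-\delta$ implies
\[
\frac1{N!}\per\,[L(\phi_i,\psi_j)]=2\Re\left[\frac{T}{\sqrt{1-\lambda}}(1+\varepsilon)\right]
\]
for some $\varepsilon\in\C$ with $|\varepsilon|\le C_\delta/K$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:int}, we must show that $J=(1-\lambda)^{-1/2}+O(1/K)$. Implied constants in this proof depend only on $\delta$. For $1/5\le|s|<1$, Lemma \ref{lem:decay} gives
\[
|W|D^{-2}\le D^{-2}e^{-\delta K/(200D)}=O(K^{-2}).
\]

For $|s|\le1/5$, put $\sigma=s/(1-cs)$, so that $|\sigma|\le1/4$. By \eqref{eq:subst}, we have $W=e^{KV}$ with
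\[
V=-\sum_{m\ge2}\frac{\sigma^m\sum_i(\zeta_i-c)^m+\bar\sigma^m\sum_j(\xi_j-c)^m}{mK}-\frac{\log\left(1+(1-c^2)|\sigma|^2\right)}{1-c^2}.
\]
Each inner sum has modulus at most $2^{m-2}K$. Hence $V=-Q+V_3+O(|s|^4)$, where
\[
Q=|s|^2+\tfrac12(\alpha s^2+\beta\bar s^2)
\]
and $V_3$ is a homogeneous cubic in $s,\bar s$ with bounded coefficients. We have $\Re Q\ge\delta|s|^2/2$, and Lemma \ref{lem:decay} gives $\Re V\le-\delta|s|^2/32$. Also, $D^{-2}=1+4c\,\Re s+O(|s|^2)$. The inequality $|e^a-e^b(1+a-b)|\le|a-b|^2\max(|e^a|,|e^b|)$ now yields
\[
\frac W{D^2}=e^{-KQ}(1+KV_3+4c\,\Re s)+O\left((|s|^2+K|s|^4+K^2|s|^6)e^{-\delta K|s|^2/32}\right).
\]
The odd terms integrate to zero over $|s|\le1/5$. The integral of the error term is $O(K^{-2})$, and so is the integral of $|e^{-KQ}|$ over $|s|>1/5$.

As a quadratic form in $(\Re s,\Im s)$, $Q$ has determinant $1-\alpha\beta$. Thus
\[
\int_\C e^{-KQ}\,dA=\frac{\pi}{K\sqrt{1-\lambda}},
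\]
where the branch is identified by deforming $(\alpha,\beta)$ linearly to $(0,0)$. Since $(N+1)(1-c^2)=K(1+1/N)$ and $K\le N$, the result follows.
\end{proof}

\section{local limit laws for finite free convolutions}
Fix one of the settings (A), (B), (C). Let $p_N,q_N$ be monic polynomials of degree $N$ whose root distributions satisfy $\mu_N\Rightarrow\mu$ and $\nu_N\Rightarrow\nu$. Assume that $\mu,\nu$ are non-degenerate probability laws, not both supported on two points. Let $r_N$ be the function \eqref{eq:r} associated with $p_N$ and $q_N$.

\subsection{Continuation of the subordination functions}
We first show that the solution of \eqref{eq:sys} persists for finite $N$.

\begin{lemma}\label{lem:cont}
Every point $x_0$ of the bulk is the center of a disc $B\subset\C$ on which the system \eqref{eq:sys} for $(\mu,\nu)$, and that for $(\mu_N,\nu_N)$ with $N$ large, have solutions analytic in $x$. The latter converge to the former uniformly on $B$ and stay in a compact subset of $\U^2$. The associated functions satisfy $\lambda_N\to\lambda$ and $\Lambda_N\to\Lambda$ uniformly on $B$, and $|\lambda_N|\le1-\delta$ there for some $\delta>0$.
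\end{lemma}
\begin{proof}
Let $(w_1,w_2)$ be the solution at $x_0$ given by Proposition \ref{prop:bulk}. On a small bidisc around $(x_0,w_1)$, the functions
\[
\Psi_N(x,w)=w-\Phi_{\nu_N}(x,\Phi_{\mu_N}(x,w))
\]
are analytic for large $N$. They converge uniformly to the function $\Psi$ formed with $\mu$ and $\nu$. We have $\Psi(x_0,w_1)=0$ and $\partial_w\Psi(x_0,w_1)=1-\lambda\ne0$.

Choose a small closed disc around $w_1$ containing no other zero of $\Psi(x_0,\cdot)$. By Rouch\'e's theorem, for $x$ near $x_0$ and $N$ large, each of $\Psi(x,\cdot)$ and $\Psi_N(x,\cdot)$ has exactly one zero in this disc. The argument principle expresses this zero as a contour integral, which is analytic in $x$ and converges uniformly as $N\to\infty$. The remaining assertions follow by continuity after shrinking $B$.
\end{proof}

For real $x\in B$, the bound $|\lambda_N|<1$ and the Schwarz--Pick lemma show that this is the only solution $(\omega_1,\omega_2)$ of \eqref{eq:sys} for $(\mu_N,\nu_N)$. We use it to scale the matrix in \eqref{eq:r}. In (A), put
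\[
\phi(a)=(\omega_1-a)/F,\qquad\psi(b)=\omega_2-b.
\]
In the other two settings we have $L_x(a,b)=\kappa\,\epsilon(a)\epsilon(b)(1-yab)$. Here $\kappa=x$ and $\epsilon=1$ in (B), while $\kappa=-ie^{ix/2}$ and $\epsilon(a)=e^{-i(\arg a)/2}$ in (C). We then put
\[
\phi(a)=\kappa\,\epsilon(a)\frac{1-\omega_1a}{1-\eta},\qquad\psi(b)=\epsilon(b)(1-\omega_2b).
\]
In all cases, $T_N(x)=\prod_i\phi(a_i)\psi(b_i)$ is analytic and zero-free on $B$. In the additive case, for instance,
\[
T_N=\frac{p_N(\omega_1)q_N(\omega_2)}{(\omega_1+\omega_2-x)^N},\qquad\lambda_N=\left(F_{\mu_N}'(\omega_1)-1\right)\left(F_{\nu_N}'(\omega_2)-1\right).
\]

\subsection{Local limit theorems on $\R$, $\R_+$ and $\T$}
We come to the first main result.

\begin{thm}\label{thm:local}
Let $I$ be a compact interval in the bulk of the free convolution of $\mu$ and $\nu$, and let $\rho$ be the density of this law. Then:
\begin{enumerate}[$(1)$]
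\item Uniformly for $x\in I$,
\[
r_N(x)=2\Re\left[\frac{T_N(x)}{\sqrt{1-\lambda_N(x)}}\left(1+O(1/N)\right)\right].
\]
\item For any points $x_N\in I$, the sequence $r_N$ has a cosine limit at $x_N$ with densities $N\rho(x_N)$.
\item For large $N$, the zeros of $r_N$ in $I$ are simple. Uniformly over consecutive zeros $x<x'<x''$ in $I$,
\[
N\rho(x)(x'-x)\to1\qquad\text{and}\qquad\frac{x''-x'}{x'-x}=1+O(1/N).
\]
\end{enumerate}
\end{thm}
\begin{proof}
By compactness, we may assume that $I$ lies inside one disc $B$ of Lemma \ref{lem:cont}. Using $F=\omega_1+\omega_2-x$ in (A), and $y\eta=\omega_1\omega_2$ together with \eqref{eq:sys} in (B) and (C), we find by direct expansion that
\begin{equation}\label{eq:k}
k(a,b):=\frac{L_x(a,b)}{\phi(a)\psi(b)}=1-y\,u_{\mu_N}(\omega_1,a)\,u_{\nu_N}(\omega_2,b).
\end{equation}
By \eqref{eq:u}, every row and column of $[k(a_i,b_j)]$ has average $1$, and the average of $(k(a_i,b_j)-1)^2$ over all $i,j$ is $\lambda_N$.

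Let $x\in I$. In (A) and (B), $L_x(a,b)$ is a real bilinear form in the vectors $(1,a)$ and $(1,b)$. The numbers $\phi(a)$ and $\psi(b)$ are the images of these vectors under real-linear isomorphisms $\R^2\to\C$, because $\omega_1,\omega_2\notin\R$. In (C) the same is true for the vectors $\epsilon(a),\epsilon(b)\in\C$. Indeed, $L_x=2\Im(e^{ix/2}\epsilon(a)\epsilon(b))$, $a\epsilon(a)=\overline{\epsilon(a)}$, and $|\omega_1|,|\omega_2|<1$.

In each case $\overline{\phi(a)}/\phi(a)$ is, up to a unimodular constant, an injective M\"obius function of $a$. It depends continuously on $\omega_1$, uniformly in $a$. The same holds for $\psi$. So the assumptions of Section 3 are met for large $N$. Moreover, $|\int\bar\phi/\phi\,d\mu_N|$ converges uniformly on $I$ to the corresponding continuous function for $\mu$. That function is less than $1$ because $\mu$ is non-degenerate. Hence $K/N$ is bounded away from zero, and Theorem \ref{thm:per} gives (1).

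Next, differentiate the identity $\iint k\,d\mu_Nd\nu_N=1$ with respect to $x$. Since $k$ has average $1$ in each variable separately, we get
\[
\frac{T_N'}{NT_N}=\int\frac{\partial_x\phi}\phi\,d\mu_N+\int\frac{\partial_x\psi}\psi\,d\nu_N=\iint\frac{\partial_xL_x(a,b)}{\phi(a)\psi(b)}\,d\mu_N(a)\,d\nu_N(b)=\Lambda_N.
\]
The last equality is immediate in (A) and (B), where $\partial_xL_x=1$. In (C) the integrand is
\[
\frac i2\,\frac{(1-\eta)(1+yab)}{(1-\omega_1a)(1-\omega_2b)},
\]
and one uses $\int a(1-\omega_1a)^{-1}d\mu_N=h_{\mu_N}(\omega_1)/(1-\eta)$ and its analogue for $\nu_N$.

Put $E_N=T_N/\sqrt{1-\lambda_N}$. By Cauchy's estimates, $E_N'/E_N=N\Lambda_N+O(1)$ on a complex neighborhood of $I$. Hence, for bounded $t$,
\[
E_N\left(x_N+\frac t{N\rho(x_N)}\right)=E_N(x_N)\exp\left(\frac{t\Lambda(x_N)}{\rho(x_N)}+o(1)\right).
\]
Since $|\Im\Lambda|=\pi\rho$ on $I$ by Proposition \ref{prop:bulk}, statement (1) on a slightly larger interval and Lemma \ref{lem:real} imply (2).

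As the points $x_N$ are arbitrary, Hurwitz's theorem gives the simplicity of the zeros and the first assertion on gaps in (3). For the second, let $\Theta_N$ be a continuous argument of $E_N$ on $I$. Then $|\Theta_N'|=N(\pi\rho+o(1))$ and $\Theta_N''=O(N)$. By (1), every zero $x\in I$ satisfies $\cos\Theta_N(x)=O(1/N)$. The increment of $\Theta_N$ between consecutive zeros is therefore within $O(1/N)$ of a multiple of $\pi$. By the first assertion, its modulus is $\pi+O(1/N)$. The mean value theorem now shows that both $x'-x$ and $x''-x'$ equal $\pi|\Theta_N'(x')|^{-1}(1+O(1/N))$.
\end{proof}

Belinschi \cite{Bel} showed that $\mu\boxplus\nu$ has no singular continuous part, and that its absolutely continuous part is carried by an open set on which the density is analytic. So the bulk has full measure when there are no atoms. By Theorem \ref{thm:local}, each compact interval $I$ in the bulk contains $N\int_I\rho+o(N)$ roots. Exhausting the bulk by finite unions of such intervals, we obtain the following global statement.

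\begin{cor}
In setting \textup{(A)}, suppose that $\mu\boxplus\nu$ has no atoms, and let $x_1\le\dots\le x_N$ be the roots of $p_N\boxplus_Nq_N$. Then, for every $\varepsilon>0$, all but $o(N)$ indices $j$ satisfy $|N\rho(x_j)(x_{j+1}-x_j)-1|<\varepsilon$.
\end{cor}

\section{repeated differentiation and cosine universality}

\subsection{A uniform asymptotic formula}
Let $f\in\LP$ be not of the form $Ce^{bz}$. By \eqref{eq:LP}, the function $\ell=f'/f$ maps $\C^+$ into $\C^-$. For $n\ge1$ we set
\[
H(w)=H_n(w)=w-\frac n{\ell(w)},\qquad w\in\C^+.
\]
When $f$ is not a polynomial, $|v\ell(iv)|\to\infty$ as $v\to\infty$. Thus $-1/\ell$ is the Voiculescu transform of a $\boxplus$-infinitely divisible law $\tau$ (see \cite{BV}), and $H_n$ is the left inverse of $F_{\tau^{\boxplus n}}$. It plays the role of the global inverse in \cite{AWZ}. The consequence of this structure that we need is the following factorization.

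\begin{lemma}\label{lem:fact}
Let $\Psi(w)=\kappa w+\varphi(w)$, where $\kappa\in\R$ and $\varphi:\C^+\to\C^-\cup\R$ is analytic. Suppose that $\Psi\not\equiv0$ and $\Psi(\omega)=0$ for some $\omega\in\C^+$. Then $\Psi(w)=(w-\omega)(w-\bar\omega)g(w)$, where $g$ maps $\C^+$ into $\C^-$ and
\begin{equation}\label{eq:harnack}
\frac{\Im w\,\Im\omega}{|w-\bar\omega|^2}\le\left|\frac{g(w)}{g(\omega)}\right|\le\frac{|w-\bar\omega|^2}{\Im w\,\Im\omega},\qquad w\in\C^+.
\end{equation}
\end{lemma}
\begin{proof}
By the Nevanlinna representation, $\Psi$ is the sum of a real affine function and $\int(1+tw)(w-t)^{-1}d\sigma(t)$, where $\sigma$ is a finite positive measure. We have $\sigma\ne0$, since $\Psi$ has a non-real zero. This formula extends $\Psi$ to $\C^-$, with $\Psi(\bar\omega)=0$. The second divided difference at $w,\omega,\bar\omega$ then gives the factorization with
\[
g(w)=\int\frac{1+t^2}{|\omega-t|^2}\,\frac{d\sigma(t)}{w-t}.
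\]
The function $\log|\cdot|$ is $1$-Lipschitz for the hyperbolic metric $|dw|/|\Im w|$. So the Schwarz--Pick lemma bounds $\bigl|\log|g(w)/g(\omega)|\bigr|$ by the hyperbolic distance $d$ from $w$ to $\omega$. Finally,
\[
e^d=\frac{(|w-\bar\omega|+|w-\omega|)^2}{4\,\Im w\,\Im\omega}\le\frac{|w-\bar\omega|^2}{\Im w\,\Im\omega}.\qedhere
\]
\end{proof}

Let $x\in\R$. Suppose that $H$ is not constant and that $H(\omega)=x$ for some $\omega\in\C^+$. By Lemma \ref{lem:fact}, $\omega$ is unique and $H'(\omega)\ne0$. Since $\omega$ is a fixed point of the self-map $x+n/\ell$ of $\C^+$, we have $|1-H'(\omega)|\le1$. In particular, $\Re H'(\omega)>0$ and $|H'(\omega)|\le2$. We define
\[
\theta=\arg(\omega-x),\qquad M=M(f,n,x)=n\,|H'(\omega)|\sin^2\theta,\qquad d=\frac{n\sin\theta}{\pi|\omega-x|}.
\]
In all other cases we put $M=0$.

\begin{thm}\label{thm:PR}
There are absolute constants $M_0,C>0$ such that $M>M_0$ implies
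\[
\frac{f^{(n)}(x)}{n!}=2\Re\left[\frac{f(\omega)}{(\omega-x)^n\sqrt{2\pi nH'(\omega)}}(1+\varepsilon)\right]
\]
for some $\varepsilon\in\C$ with $|\varepsilon|\le C/M$.
\end{thm}
\begin{proof}
The function $f$ is a locally uniform limit of real-rooted real polynomials of degree greater than $n$ that do not vanish at $x$. By Hurwitz's theorem, all quantities in the statement converge along such an approximation. So we may assume that $f$ is such a polynomial, with roots $a_j$. After an affine change of variable, $x=0$ and $|\omega|=1$. Put $v=\Im\omega=\sin\theta$. All constants below are absolute.

Let $R(w)=f(w)/w^n$, and let $S$ be a logarithm of $R$ on $\C^+$. The function $w^2S'(w)=w^2\ell(w)-nw$ vanishes at $\omega$, and it differs from $\sum_ja_j^2/(w-a_j)$ by a real affine function. Lemma \ref{lem:fact} and a direct differentiation give
\begin{equation}\label{eq:S}
S'(w)=\frac{(w-\omega)(w-\bar\omega)g(w)}{w^2},\qquad S''(\omega)=\frac{nH'(\omega)}{\omega^2},
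\end{equation}
so that $M=v^2|S''(\omega)|=2v^3|g(\omega)|$. We construct a path $\Gamma$ through $\omega$ and estimate $\int_\Gamma R(w)\,dw/w$.

\emph{The central arc.} By \eqref{eq:harnack} and \eqref{eq:S}, the quotient $S'(w)/[S''(\omega)(w-\omega)]$ is bounded on the disc $|w-\omega|\le v/2$. On this disc, therefore,
\begin{equation}\label{eq:local}
S(w)-S(\omega)=\tfrac12S''(\omega)(w-\omega)^2\bigl(1+O(|w-\omega|/v)\bigr).
\end{equation}
Take a square root and invert. We obtain an absolute constant $r>0$ and a conformal map $w(\tau)$ of $\{|\tau|<4r\}$ into this disc such that
\[
w(0)=\omega,\qquad w'(0)=i\omega\sqrt{\frac M{nH'(\omega)}},\qquad S(w(\tau))=S(\omega)-\frac{M\tau^2}2 .
\]
Note that $|w'(0)|=v$ and $|w(\tau)|\ge1/2$. By Cauchy's estimates,
\[
\frac{w'(\tau)}{w(\tau)}=\frac{w'(0)}\omega\left(1+c_1\tau+O(|\tau|^2)\right),\qquad|\tau|\le2r,
\]
with $c_1=O(1)$. Hence the arc $w([-r,r])$ contributes
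\begin{equation}\label{eq:central}
\frac1{2\pi i}\int R(w)\frac{dw}w=\frac{R(\omega)}{\sqrt{2\pi nH'(\omega)}}\left(1+O(1/M)\right).
\end{equation}

\emph{The tails.} Extend each end of the central arc, keeping $\Re S$ constant, until $R$ is purely imaginary. This changes $\tau^2$ by at most $\pi/M$, so we remain in $|\tau|\le2r$ when $M_0$ is large. The contribution of these short arcs is absorbed by the error in \eqref{eq:central}. Let $w_*$ be either of the new endpoints.

By \eqref{eq:S}, the only non-real critical points of the real rational function $R$ are $\omega$ and $\bar\omega$. So the half of $\{|z|<|R(\omega)|\}\setminus\R$ that contains $R(w_*)$ is free of critical values. On this half-disc, $R$ has an inverse branch taking $R(w_*)$ to $w_*$. The branch has values in $\C^+$, because $R$ maps $\R\cup\{\infty\}$ into itself. We continue the path along the image of the segment from $R(w_*)$ to $0$. This algebraic arc ends at a root of $f$, and along it $S=S(w_*)-t$ with $0\le t<\infty$.

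Two bounds hold on this arc. First, the inverse of $S$ is analytic, with values in $\C^+$, on the disc of radius $1$ about each point $S(w_*)-t$. The Schwarz--Pick lemma gives
\[
|S'(w)|\ge\frac1{2\,\Im w}.
\]
Second, $|S(w)-S(\omega)|\ge Mr^2/2$ on the arc. By \eqref{eq:local}, $|w-\omega|/v$ is bounded below, and hence so is $|w-\omega|/|w-\bar\omega|$. Now \eqref{eq:harnack} and \eqref{eq:S} give
\[
|S'(w)|\ge c_2\,\frac{M\,\Im w}{v^2|w|^2}
\]
with $c_2>0$. Multiplying the two bounds, we find
\[
\frac{1}{|wS'(w)|}=O\left(\frac v{\sqrt M}\right)=O\left(|nH'(\omega)|^{-1/2}\right).
\]
Each tail therefore contributes $O\bigl(|R(\omega)|\,|nH'(\omega)|^{-1/2}e^{-Mr^2/2}\bigr)$. So \eqref{eq:central} also holds for the whole path $\Gamma$.

\emph{The winding number.} Close $\Gamma$ by its reflection in $\R$, traversed backwards. By Cauchy's formula, the theorem will follow once we show that this closed curve has winding number $1$ about $0$.

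The curve avoids the set $\Omega=\{|R|>|R(\omega)|\}\subset\C\cup\{\infty\}$. So does the unit circle. Indeed,
\[
\log|R(e^{it})|=\text{const}+\frac12\sum_j\log(1+a_j^2-2a_j\cos t)
\]
is a concave function of $\cos t$ with a critical point at $t=\theta$. Since $\Re H'(\omega)>0$, the points $(1\pm\epsilon)\omega$ belong to $\Omega$ for all small $\epsilon>0$. By the maximum principle, each component of $\Omega$ contains one of the poles $0,\infty$ of $R$. Hence $(1-\epsilon)\omega$ is connected in $\Omega$ to $0$, and $(1+\epsilon)\omega$ to $\infty$. The curve crosses the radial segment between these two points only once, at $\omega$. It does so counterclockwise, because $\Im(w'(0)/\omega)>0$. The winding number is therefore $1$.
\end{proof}

\begin{thm}\label{thm:cos}
For every $t_0>0$ there is a constant $C(t_0)$ with the following property. Whenever $M=M(f,n,x)>C(t_0)$, there are $A>0$ and $\vartheta\in\R$ such that
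\[
\left|Ae^{-\pi t\cot\theta}f^{(n)}(x+t/d)-\cos(\pi t+\vartheta)\right|\le\frac{C(t_0)}M,\qquad-t_0\le t\le t_0.
\]
Moreover, if $M(f_k,n_k,x_k)\to\infty$, then $f_k^{(n_k)}$ has a cosine limit at $x_k$ with the corresponding densities $d_k$.
\end{thm}
\begin{proof}
Implied constants now depend only on $t_0$. Put $v=\Im\omega$ and $x_t=x+t/d$, so that $x_t-x=\pi tv|H'(\omega)|/M$. Lemma \ref{lem:fact}, applied to $H-x$, gives
\[
H(\omega+v\tau)-x=vH'(\omega)\,\tau\,(1+O(|\tau|)),\qquad|\tau|\le1/2.
\]
For large $M$, the equation $H(\omega_t)=x_t$ thus has a solution, smooth in $t$, with
\[
\omega_t=\omega+O(v/M),\qquad H'(\omega_t)=H'(\omega)(1+O(1/M)).
\]
Since $|H'(\omega)|\le2$, we also have $\omega_t-x_t=\omega-x+O(v/M)$. It follows that $M(f,n,x_t)=M+O(1)$. Using $\ell(\omega_t)=n/(\omega_t-x_t)$, we compute
\[
\frac{\partial}{\partial t}\log\frac{f(\omega_t)}{(\omega_t-x_t)^n}=\frac n{d\,(\omega_t-x_t)}=\pi(\cot\theta-i)+O(1/M).
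\]
Integrate this and apply Theorem \ref{thm:PR} at $x_t$. This gives the estimate, with $A$ and $\vartheta$ independent of $t_0$. The last assertion then follows from Lemma \ref{lem:real}.
\end{proof}

\subsection{Cosine universality}
It remains to verify that $M\to\infty$ for a fixed function. Once more, we pass from weak convergence of the rescaled zeros to locally uniform convergence of the inverse maps $H_n$.

\begin{thm}\label{thm:CU}
Let $f\in\LP$ be neither a polynomial nor of the form $Ce^{bz}$. Suppose that either $\gamma>0$ in \eqref{eq:LP}, or there is $c>0$ with the following property:
\begin{enumerate}
\item[\textup{(R)}] for each $\epsilon\in(0,1)$ and all sufficiently large $r$, each of the two intervals $\pm[r,(1+\epsilon)r]$ contains at least $c\,\epsilon\,r|\ell(ir)|$ zeros of $f$, counted with multiplicity.
\end{enumerate}
Then $\liminf_nM(f,n,x)/n>0$ for every $x\in\R$. In particular, \eqref{eq:CU} holds locally uniformly in $\C$, with $C_n>0$ and $|D_n-x|\le C_n$.
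\end{thm}
\begin{proof}
Choose $r_n\to\infty$ such that $r_n|\ell(ir_n)|=n$ for large $n$, and set $\ell_n(w)=r_n\ell(r_nw)/n$. Since $|\ell_n(i)|=1$, every subsequence has a further subsequence along which $\ell_n$ converges locally uniformly to an analytic map $\ell_*:\C^+\to\C^-\cup\R$ with $|\ell_*(i)|=1$. This map has no zeros, and along the same subsequence
\[
\frac{H_n(r_nw)-x}{r_n}\to w-\frac1{\ell_*(w)}.
\]
Suppose that the limit has a simple zero $\omega_*\in\C^+$. By Hurwitz's theorem, $M/n$ then tends to $\sin^2(\arg\omega_*)\,|1-(1/\ell_*)'(\omega_*)|>0$. So it suffices to find such a zero. If $\gamma>0$, then $\ell_*(w)=-w$, and we take $\omega_*=i$.

Assume (R). Give mass $1/n$ to each point $a/r_n$, where $a$ runs through the zeros of $f$. These measures represent $\ell_n$ in the Nevanlinna formula, so they converge vaguely to the representing measure $m_*$ of $\ell_*$. By (R), we have $m_*(\pm[t,(1+\epsilon)t])\ge c\,\epsilon\,t|\ell_*(it)|$ for all $t>0$ and $\epsilon\in(0,1)$. Differentiation of measures gives
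\begin{equation}\label{eq:lower}
dm_*(t)\ge c\,\bigl|\ell_*(i|t|)\bigr|\,dt\qquad\text{on }\R\setminus\{0\}.
\end{equation}
On the other hand,
\[
t|\ell_*(it)|\ge-t\,\Im\ell_*(it)\ge\tfrac12m_*([-t,t]).
\]
Since $1/t$ is integrable neither at $0$ nor at $\infty$, these two inequalities force $m_*(\{0\})=0$ and $m_*(\R)=\infty$. In particular, $\Phi=1/\ell_*$ is a self-map of $\C^+$ other than the identity.

Suppose that $\Phi$ has no fixed point in $\C^+$. By the Denjoy--Wolff theorem, it has a boundary fixed point $t\in\R\cup\{\infty\}$ with angular derivative at most $1$. If $t\in\R\setminus\{0\}$, then $\ell_*(t+iv)$ tends to the real number $1/t$ as $v\downarrow0$, which contradicts \eqref{eq:lower}. If $t=0$, then $m_*(\{0\})=\lim_{v\downarrow0}iv\ell_*(iv)\ge1$. If $t=\infty$, then $\Im\Phi(iv)\ge v$, so $v|\ell_*(iv)|\le1$ for all $v$ and $m_*$ is finite. All three cases are impossible. Hence $\Phi$ has a fixed point in $\C^+$, and it is a simple zero of $w-\Phi(w)$ by Lemma \ref{lem:fact}.

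The last assertion follows from Theorem \ref{thm:cos}, after a translation of $t$ by at most $1$ to remove the phase.
\end{proof}

Let $n_+(r)$ and $n_-(r)$ count the zeros of $f$ in $(0,r]$ and in $[-r,0)$. With the notation of \eqref{eq:LP}, put $b(r)=b+\sum_{|a_j|\le r}1/a_j$.

\begin{cor}
Let $f$ be a real entire function of order $\alpha\in(0,2)$ with only real zeros. Suppose that $n_+$ and $n_-$ are regularly varying of index $\alpha$, and that their ratio stays bounded away from $0$ and $\infty$. If $\alpha=1$, assume also that $rb(r)=O(n_+(r))$. Then \eqref{eq:CU} holds.
\end{cor}
\begin{proof}
By Hadamard's theorem, $f\in\LP$ and $\gamma=0$. Split the logarithmic derivative of \eqref{eq:LP} at $|a_j|=r$. Karamata's theorem gives
\[
r|\ell(ir)-b(r)|\le m+n_+(r)+n_-(r)+\sum_{|a_j|>r}\frac{r^2}{a_j^2}=O(n_+(r)).
\]
If $\alpha>1$, the same theorem gives $rb(r)=O(n_+(r))$. If $\alpha<1$, then $f$ has genus zero, so $b(r)=-\sum_{|a_j|>r}1/a_j$, and this bound holds again. Thus $r|\ell(ir)|=O(n_+(r))$ in every case. Since
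\[
n_\pm((1+\epsilon)r)-n_\pm(r)\sim((1+\epsilon)^\alpha-1)\,n_\pm(r),
\]
condition (R) is satisfied.
\end{proof}

For even functions $b(r)$ vanishes identically, so the extra assumption at $\alpha=1$ is automatic. We finish by showing that, for such functions, the parameter $M$ decides the question exactly.

\begin{prop}\label{prop:even}
Let $f\in\LP$ be even and not a polynomial. There are real $A_n,C_n$ such that $A_nf^{(2n)}(C_nz)\to\cos z$ locally uniformly if and only if $M(f,2n,0)\to\infty$.
\end{prop}
\begin{proof}
Up to sign, $f(iv)=\sum_kc_kv^{2k}$ with $c_k\ge0$. The equation $H_{2n}(iv)=0$ says that the probability law $P_n$ on the integers with $P_n(k)$ proportional to $c_kv^{2k}$ has mean $n$. This equation has a solution $v>0$ for every large $n$. Thus $\theta=\pi/2$, and
\[
M(f,2n,0)=(v\,\partial_v)^2\log|f(iv)|=4\operatorname{Var}(P_n).
\]
If $M\to\infty$, Theorem \ref{thm:cos} gives a cosine limit with no exponential factor. Evenness forces $\sin\vartheta_n\to0$, which proves sufficiency.

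Conversely, suppose that the limit holds. Comparing the coefficients of $1$, $z^2$ and $z^4$, we get $c_{n+1}^2/(c_nc_{n+2})\to1$. If the variances were bounded along a subsequence, the shifted laws $P_n(n+\cdot)$ would have a weak limit point $P$ on $\mathbb Z$. It would satisfy $P(k+1)^2=P(k)P(k+2)$ for all $k$. Such a non-zero sequence is a two-sided geometric progression, which cannot have sum $1$. Hence $M(f,2n,0)\to\infty$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AWZ} M. Anshelevich, J.-C. Wang and P. Zhong, \emph{Local limit theorems for multiplicative free convolutions}, J. Funct. Anal. \textbf{267} (2014).
\bibitem{AGP} O. Arizmendi, J. Garza-Vargas and D. Perales, \emph{Finite free cumulants: multiplicative convolutions, genus expansion and infinitesimal distributions}, Trans. Amer. Math. Soc. \textbf{376} (2023).
\bibitem{AJ} O. Arizmendi and S. G. G. Johnston, \emph{Free probability via entropic optimal transport}, preprint, 2023.
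\bibitem{AP} O. Arizmendi and D. Perales, \emph{Cumulants for finite free convolution}, J. Combin. Theory Ser. A \textbf{155} (2018).
\bibitem{BES} Z. Bao, L. Erd\H{o}s and K. Schnelli, \emph{Local stability of the free additive convolution}, J. Funct. Anal. \textbf{271} (2016).
\bibitem{Bel} S. T. Belinschi, \emph{The Lebesgue decomposition of the free additive convolution of two probability distributions}, Probab. Theory Related Fields \textbf{142} (2008).
\bibitem{BB} S. T. Belinschi and H. Bercovici, \emph{A new approach to subordination results in free probability}, J. Anal. Math. \textbf{101} (2007).
\bibitem{BV} H. Bercovici and D. Voiculescu, \emph{Free convolution of measures with unbounded support}, Indiana Univ. Math. J. \textbf{42} (1993).
\bibitem{Berry} M. V. Berry, \emph{Universal oscillations of high derivatives}, Proc. R. Soc. A \textbf{461} (2005).
\bibitem{CJ} A. Campbell and J. Jalowy, \emph{P\'olya--Schur problems and free probability}, arXiv:2605.31356.
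\bibitem{COR} A. Campbell, S. O'Rourke and D. Renfrew, \emph{Universality for roots of derivatives of entire functions via finite free probability}, preprint, 2024.
\bibitem{CL} Z. Che and B. Landon, \emph{Local spectral statistics of the addition of random matrices}, Probab. Theory Related Fields \textbf{175} (2019).
\bibitem{Farmer} D. W. Farmer, \emph{Jensen polynomials are not a plausible route to proving the Riemann hypothesis}, Adv. Math. \textbf{411} (2022).
\bibitem{FR} D. W. Farmer and R. C. Rhoades, \emph{Differentiation evens out zero spacings}, Trans. Amer. Math. Soc. \textbf{357} (2005).
\bibitem{Fujie} K. Fujie, \emph{Regularity and convergence properties of finite free convolutions}, arXiv:2505.15575.
\bibitem{GK} V. Gorin and V. Kleptsyn, \emph{Universal objects of the infinite beta random matrix theory}, J. Eur. Math. Soc. \textbf{26} (2024).
\bibitem{GM} V. Gorin and A. W. Marcus, \emph{Crystallization of random matrix orbits}, Int. Math. Res. Not. (2020).
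\bibitem{HN} Y. Han and J. Niles-Weed, \emph{Approximate independence of permutation mixtures}, preprint, 2024.
\bibitem{Hayman} W. K. Hayman, \emph{A generalisation of Stirling's formula}, J. Reine Angew. Math. \textbf{196} (1956).
\bibitem{Kargin} V. Kargin, \emph{An inequality for the distance between densities of free convolutions}, Ann. Probab. \textbf{41} (2013).
\bibitem{Ki} H. Ki, \emph{The Riemann $\Xi$-function under repeated differentiation}, J. Number Theory \textbf{120} (2006).
\bibitem{KSY} D. Kunisky, D. A. Spielman and X. Yu, \emph{Inequalities for rank-two permanents and finite free convolutions}, arXiv:2608.28520.
\bibitem{Levin} B. Ya. Levin, \emph{Distribution of zeros of entire functions}, Amer. Math. Soc., 1980.
\bibitem{MSS} A. W. Marcus, D. A. Spielman and N. Srivastava, \emph{Finite free convolutions of polynomials}, Probab. Theory Related Fields \textbf{182} (2022).
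\bibitem{McC} P. McCullagh, \emph{An asymptotic approximation for the permanent of a doubly stochastic matrix}, J. Stat. Comput. Simul. \textbf{84} (2014).
\bibitem{PS} R. Pemantle and S. Subramanian, \emph{Zeros of a random analytic function approach perfect spacing under repeated differentiation}, Trans. Amer. Math. Soc. \textbf{369} (2017).
\bibitem{Szego} G. Szeg\H{o}, \emph{Bemerkungen zu einem Satz von J. H. Grace \"uber die Wurzeln algebraischer Gleichungen}, Math. Z. \textbf{13} (1922).
\end{thebibliography}

\end{document}
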